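\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Finite presentability of Goeritz groups]{The finite presentability of the mapping class groups of Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Sg}{\mathfrak H}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\PMCG}{\mathrm{PMCG}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\begin{abstract}
Cho and Koda proved that reducible Heegaard splittings of genus $2$ have finitely presented mapping class groups. We remove the reducibility hypothesis by showing that the group of an irreducible genus-$2$ splitting is finitely generated and virtually free. The hypothesis on the genus cannot be removed: in every genus $g\geq3$ we give reducible and irreducible splittings whose groups are not finitely presented. In every genus $g\geq4$ we give splittings of hyperbolic manifolds whose groups are not finitely generated, which answers a question of Minsky in the negative. As an application, the fundamental group of a space of Heegaard splittings of a hyperbolic manifold need not be finitely generated.
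\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Heegaard splitting} $(V,W;\Sigma)$ of genus $g$ expresses a closed orientable $3$-manifold $M$ as a union of two handlebodies $V$ and $W$ along their common boundary $\Sigma$, a surface of genus $g$. Its \emph{mapping class group}, or \emph{Goeritz group}, is the subgroup $\G$ of the mapping class group $\MCG(\Sigma)$ formed by the classes that extend over both handlebodies. The splitting is \emph{reducible} if some essential curve in $\Sigma$ bounds a disk on each side.

Minsky asked whether $\G$ is always finitely generated \cite{Gor}, and the question is still recorded as open in \cite{El}. Completing work of Goeritz, Scharlemann, Akbas and themselves, Cho and Koda \cite{CK} proved that $\G$ is finitely presented for every reducible splitting of genus $2$. For the $3$-sphere, finite generation was proved by Freedman and Scharlemann \cite{FS} in genus $3$ and recently by Iguchi \cite{Ig2} in all genera. It is also known for the genus-$3$ splittings of connected sums of two lens spaces \cite{CZ}.

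For irreducible splittings, $\G$ is finite when the Hempel distance is at least $4$ by Johnson \cite{Jo}, and at least $3$ by Zou \cite{Zo}. Iguchi \cite{Ig1} proved finite generation for strongly irreducible splittings of hyperbolic and spherical manifolds. This covers many irreducible splittings of genus $2$, but not those of toroidal manifolds or of Seifert manifolds with infinite fundamental group. Particular families are computed in \cite{IK} and \cite{Se1}.

In this paper we determine the genera in which finite presentability always holds.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item The Goeritz group of every Heegaard splitting of genus $2$ is finitely presented. If the splitting is irreducible, the group is virtually free.
\item For every $g\geq3$, there are both reducible and irreducible splittings of genus $g$ whose Goeritz groups are not finitely presented.
\item For every $g\geq4$, there is an irreducible genus-$g$ splitting of a hyperbolic manifold whose Goeritz group is not finitely generated. For every $g\geq5$, there is also a reducible splitting of genus $g$ whose Goeritz group is not finitely generated.
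\end{enumerate}
\end{theorem}

Finite groups count as virtually free. The reducible case of (1) is the theorem of \cite{CK}, which we quote; the rest consists of Theorems \ref{thm:two}, \ref{thm:sum}, \ref{thm:distant} and \ref{thm:five}. We do not decide whether all Goeritz groups of genus $3$ are finitely generated, nor whether those of the $3$-sphere are finitely presented.

To prove (1), we complete the genus-$2$ Teichm\"uller space in the Siegel metric. By theorems of Mess \cite{Me} and Allcock \cite{Al}, the result is a CAT(0) space. Each handlebody determines a point at infinity. When $\G$ contains a pseudo-Anosov element, we show that the geodesics joining the two points are parametrized by a convex subset of the hyperbolic plane whose quotient by $\G$ has finite area. For (2) and (3) we show that the second or the first homology of a finite-index subgroup is not finitely generated. We detect classes by commuting pairs, as Day and Putman \cite{DP} did for automorphisms of free groups, and by the components of a divisor, as Mess did for the genus-$2$ Torelli group.

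Section \ref{sec:mer} collects facts on meridians. Section \ref{sec:siegel} describes the CAT(0) space, and Section \ref{sec:two} treats genus $2$. Section \ref{sec:ex} gives the simplest examples that are not finitely presented. In Section \ref{sec:weak} we compute, up to finite index, the groups of a family of weakly reducible splittings. The last section concerns spaces of Heegaard splittings.

Curves are simple, closed and essential, and are usually identified with their isotopy classes. Mapping classes preserve orientation. We write $T_c$ for the Dehn twist about $c$ and $\langle\ ,\ \rangle$ for the algebraic intersection number.

\section{The meridians of a handlebody}\label{sec:mer}

\subsection{Waves and twists}
Let $V$ be a handlebody bounded by $\Sigma$, of genus at least $2$. A \emph{meridian} is a curve bounding a disk in $V$, and $\M(V)$ is the set of meridians. We identify two handlebodies having the same meridians. Then $\MCG(\Sigma)$ acts on the set of handlebodies, and $\G$ is the intersection of the stabilizers of $V$ and $W$.

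For a non-separating curve $a$, let $\Sigma_a$ be the closed surface obtained by cutting along $a$ and attaching two disks, the \emph{caps}. If $a\in\M(V)$, then $\Sigma_a$ bounds the handlebody $V_a$ obtained by cutting $V$ along a disk bounded by $a$. A mapping class fixing $a$ preserves $V$ if and only if the induced class on $\Sigma_a$ preserves $V_a$. The next lemma is a standard outermost disk argument.

\begin{lemma}\label{lem:wave}
Let $a\neq a'$ be non-separating meridians of $V$ in minimal position. Then $V_a$ has a meridian which is either $a'$, or the union of a component of $a'-a$ and a chord of one cap.
\end{lemma}
\begin{proof}
If $a'$ misses $a$, it is essential in $\Sigma_a$, being neither separating nor parallel to $a$. Otherwise an outermost subdisk of the disk bounded by $a'$ gives a component $\omega$ of $a'-a$ with both ends on one cap, which together with a chord bounds a disk in $V_a$. Suppose this loop is inessential in $\Sigma_a$. Then $\omega$ cuts off a disk, which contains the second cap by minimality. Every component of $a'-a$ starting on the second cap must then end on the first. So the first cap carries more endpoints than the second, which is impossible.
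\end{proof}

\begin{theorem}[McCullough \cite{Mc}, Theorem 1]\label{thm:mc}
Let $c_1,\dots,c_k$ be distinct disjoint curves, and suppose that $T_{c_1}^{n_1}\cdots T_{c_k}^{n_k}$, with all $n_i\neq0$, preserves $V$. Then each $c_i$ is a meridian or cobounds an annulus in $V$ with some $c_j$, $j\neq i$.
\end{theorem}

Let $a\in\M(V)$ and $b\in\M(W)$ be distinct, disjoint and non-separating. Let $\eta$ be an arc joining them with interior disjoint from both, and let $\delta$ be their band sum along $\eta$. The class
\[u_\eta=T_\delta T_a^{-1}T_b^{-1}\]
is trivial on $\Sigma_a$ and on $\Sigma_b$, so it lies in $\G$. It is an \emph{eyeglass twist} in the sense of \cite{FS}.

\subsection{The curve graph}
In Section \ref{sec:weak} we use the following facts about the curve graph of a closed surface of genus at least $2$. The constants depend only on the genus.
\begin{itemize}
\item[(C1)] The graph is hyperbolic \cite{MM1}, and $\M(V)$ is quasiconvex \cite{MM3}. There are curves arbitrarily far from $\M(V)$ \cite{He2}.
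\item[(C2)] For each $r$ there is $N$ such that, given two curves at distance at least $N$, only finitely many mapping classes move both by at most $r$ \cite{Bo}.
\item[(C3)] A geodesic all of whose vertices cross a curve $\gamma$ has uniformly bounded projection to the annular curve graph of $\gamma$ \cite{MM2}.
\end{itemize}

\section{The branched Siegel space}\label{sec:siegel}

In this section and the next, $\Sigma$ has genus $2$ and $H=H_1(\Sigma;\Z)$.

\subsection{The period map}
The Siegel space $\Sg$ is the symmetric space of inner products on $H\otimes\R$ compatible with the intersection form. Each of them satisfies $|\langle u,v\rangle|\leq\|u\|\|v\|$. Let $L\subset H$ be a Lagrangian summand, and extend a basis of $L$ to a symplectic basis of $H\otimes\R$. Then $\Sg$ becomes the set of symmetric $2\times2$ matrices $A+iB$ with $B>0$. The Gram matrix of the basis of $L$ is $B^{-1}$, and that of the other two vectors is $B+AB^{-1}A$. We use the invariant metric
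\[ds^2=\tfrac12\operatorname{tr}\bigl((B^{-1}dA)^2+(B^{-1}dB)^2\bigr).\]

The \emph{$L$-flow} $A+iB\mapsto A+ie^tB$ and the function $\beta_L=-\frac12\log\det B$ depend only on $L$. The flow lines are unit speed geodesics and $\beta_L$ is their Busemann function. In particular $\beta_L$ is convex and $-\nabla\beta_L$ generates the flow. For $t\geq0$ the flow does not increase lengths of paths, and it multiplies norms of vectors of $L$ by $e^{-t/2}$.

Let $\lambda_1\leq\lambda_2$ be the first two successive minima of the lattice $H$, as functions on $\Sg$. Their logarithms are $1$-Lipschitz. By Mahler's criterion, $\{\lambda_1\geq\epsilon\}$ is compact modulo $\mathrm{Sp}(H)$ for each $\epsilon>0$.

For a splitting of $H$ into two symplectic summands of rank $2$, the inner products making the summands orthogonal form a complete totally geodesic submanifold $D\cong\HH\times\HH$. These submanifolds are disjoint and form a locally finite family. Let $\D$ be their union, and let $\T$ be the Teichm\"uller space of $\Sigma$.

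\begin{theorem}[Mess \cite{Me}]
The period map, which assigns to a Riemann surface its Hodge norm, is a universal covering $\pi:\T\to\Sg-\D$ with the Torelli group as deck group. A small loop around a component of $\D$ corresponds to the Dehn twist about a separating curve.
\end{theorem}

Let $X$ be the completion of $\T$ in the pulled-back metric. The group $\MCG(\Sigma)$ acts on $X$ by isometries, and $\pi$ extends to a $1$-Lipschitz map $X\to\Sg$ whose fibers are the orbits of the Torelli group. Near a point of $X-\T$, it is the infinite cyclic branched covering of a ball along a component of $\D$. We call the components of $X-\T$ \emph{walls}. Each wall maps isometrically onto a component of $\D$. Its stabilizer in the Torelli group is generated by a separating twist $T_\gamma$, which fixes it pointwise. We call $\gamma$ the \emph{curve of the wall}. Note that a pseudo-Anosov class preserves no wall.

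\begin{theorem}[Allcock \cite{Al}, Theorem 1.3]
The space $X$ is CAT$(0)$.
\end{theorem}

Allcock's theorem concerns the completed universal cover of the complement of a locally finite union of totally geodesic submanifolds of codimension $2$ in a complete nonpositively curved manifold. It requires the local complements to be aspherical and the tangent cones of the completion to be CAT(0). Here these are $\mathbb C^2\times\mathbb C^*$ and the product of $\R^4$ with the Euclidean cone over $\R$. For general facts on CAT(0) spaces see \cite{BH}.

\subsection{Geodesics}
A \emph{break} of a geodesic $c$ in $X$ is an interior point at which $\pi\circ c$ is not locally geodesic.

\begin{lemma}\label{lem:break}
A geodesic segment in $X$ either lies in a wall, and then has no break, or meets the walls in finitely many points. A break lies over a component $D$ of $\D$, and the incoming and outgoing unit tangent vectors there have the same orthogonal projection to $TD$. Consecutive breaks lie over different components.
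\end{lemma}
\begin{proof}
A subsegment with interior in $\T$ and ends on walls projects to a geodesic. It joins different components of $\D$, since these are convex. By local finiteness, the lengths of such subsegments of the given segment are bounded below. So the segment consists of finitely many pieces, each lying in a wall or having interior in $\T$, and each projecting to a geodesic.

Let two pieces meet at $p$, lying over $D$, and take points $q_\pm$ near $p$ on the two pieces. For $z\in D$ near $\pi(p)$, the segments from $\pi(q_\pm)$ to $z$ lift to paths from $q_\pm$ to one point of the wall. Hence $d(\pi(q_-),z)+d(z,\pi(q_+))$ has a local minimum on $D$ at $\pi(p)$, and the two projections to $TD$ agree. In particular, if one of the pieces lies in the wall, so does the other.
\end{proof}

\begin{lemma}\label{lem:discrete}
For $x,y\in X$ and $R>0$, the distances $d(x,hy)$ with $h\in\MCG(\Sigma)$ take only finitely many values in $[0,R]$.
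\end{lemma}
\begin{proof}
Suppose $d(x,hy)\leq R$, and let the breaks of $[x,hy]$ lie over $D_1,\dots,D_m$ in this order. Only finitely many components of $\D$ meet the closed $R$-ball about $\pi(x)$, and within this ball they are a definite distance apart. So $m$ is bounded, and there are finitely many possibilities for $(D_1,\dots,D_m,\pi(hy))$. By Lemma \ref{lem:break}, the images of the breaks form a critical point of the convex function
\[d(\pi(x),z_1)+d(z_1,z_2)+\dots+d(z_m,\pi(hy))\]
on $D_1\times\dots\times D_m$. Thus $d(x,hy)$ is the minimum of this function, which depends only on these data.
\end{proof}

\subsection{Handlebodies at infinity}
We regard points of $\T$ as hyperbolic surfaces, and use two standard comparisons.
\begin{itemize}
\item[(H1)] Every $v\in H$ is a sum of classes of simple closed geodesics of total length at most $\sqrt{4\pi}\,\|v\|$.
\item[(H2)] For each $\epsilon>0$ there is $\epsilon'>0$ such that a simple closed geodesic shorter than $\epsilon'$ has Hodge norm less than $\epsilon$.
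\end{itemize}
For (H1), integrate the harmonic form dual to $v$ to a map $\Sigma\to\R/\Z$, and find a short regular fiber by the coarea formula and the Cauchy--Schwarz inequality. For (H2), use a dual closed form supported in the collar.

Let $U=\{x\in X\mid\lambda_2(\pi(x))<1/4\}$. At a point of $U\cap\T$, the simple closed geodesics shorter than $1$ are disjoint by the collar lemma, and by (H1) two of them are homologically independent. So they are all meridians of a unique handlebody, and this handlebody is locally constant on $U\cap\T$. Walls do not locally separate $X$. We therefore obtain an equivariant partition of $U$ into open sets $U_V$ indexed by the handlebodies. On $U_V$, the vectors of $H$ of norm less than $1/4$ lie in the Lagrangian $L_V=\ker(H\to H_1(V))$.

\begin{lemma}\label{lem:ray}
Each handlebody $V$ determines a point $\xi_V\in\partial X$ and a Busemann function $\beta_V$ at $\xi_V$, equivariantly under $\MCG(\Sigma)$, with the following properties.
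\begin{enumerate}
\item Every ray to $\xi_V$ eventually lies in $U_V$ and projects there to an $L_V$-flow line.
\item On $U_V$ we have $\beta_V=\beta_{L_V}\circ\pi$.
\item If a wall meets $U_V$, its curve is a meridian of $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $L=L_V$. Let $D$ be the component of $\D$ given by $H=H'\oplus H''$, and suppose that two independent vectors of $L$ have norm less than $1/4$ at some point of $D$. Their components in $H'$ and $H''$ also have norm less than $1/4$. These components therefore have pairwise zero intersection, and so lie in $L$. Hence $L=(L\cap H')\oplus(L\cap H'')$. In an adapted basis $D$ is the set of diagonal matrices, which is invariant under the $L$-flow. It follows that a forward flow line starting in $\pi(U_V\cap\T)$ never meets $\D$. So the forward flow lifts to $U_V\cap\T$. The lifted lines are geodesic rays, since $\pi$ is $1$-Lipschitz.

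We claim that $U_V\cap\T$ is connected. Take $\epsilon'<1$ as in (H2) for $\epsilon=1/4$. For a pair $\alpha$ of distinct disjoint non-separating meridians of $V$, let $S_\alpha\subset\T$ be the set where both are shorter than $\epsilon'$. It lies in $U_V$, and Fenchel--Nielsen coordinates show that it is connected. Moreover $S_\alpha$ meets $S_{\alpha'}$ when $\alpha\cup\alpha'$ consists of three disjoint curves. The dual tree of the non-separating disk complex of $V$ is connected \cite[Section 1.1]{CK}, so $\bigcup S_\alpha$ is connected. By (H1) every lifted ray enters this union, and the claim follows.

As the flow does not increase lengths, all lifted rays are asymptotic. Let $\xi_V$ be their endpoint. By continuity, the ray to $\xi_V$ from any point of $U_V$ projects to a flow line. Since $\lambda_2\to0$ along a lifted ray, a ball of fixed radius centered far out on it lies in $U$, and hence in $U_V$. This proves (1).

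A Busemann function at $\xi_V$ is $1$-Lipschitz and decreases at unit rate along the lifted rays. So on $U_V\cap\T$ its gradient agrees almost everywhere with that of $\beta_L\circ\pi$. The two functions differ by a constant, which we normalize to be zero. This gives (2) and equivariance.

If a wall with curve $\gamma$ meets $U_V$, then $T_\gamma$ fixes a point of $U_V$ and so preserves $V$. Now (3) follows from Theorem \ref{thm:mc}.
\end{proof}

\section{The mapping class groups of the irreducible genus-$2$ splittings}\label{sec:two}

Throughout the section, $(V,W;\Sigma)$ is an irreducible splitting of genus $2$. Since there are no genus-$2$ splittings of distance $1$, every meridian of $V$ crosses every meridian of $W$.

\subsection{The case without pseudo-Anosov elements}

\begin{lemma}\label{lem:nopa}
If $\G$ contains no pseudo-Anosov element, then it is virtually cyclic or contains $\mathrm{SL}_2(\Z)$ with finite index.
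\end{lemma}
\begin{proof}
Assume $\G$ is infinite, and let $\G_0$ be the subgroup acting trivially on $H/3H$. By Ivanov \cite[Chapter 7]{Iv}, $\G$ preserves a non-empty multicurve $C$ with the following properties. The group $\G_0$ fixes each component of $C$ and of $\Sigma-C$, and the group it induces on a component of $\Sigma-C$ is trivial or contains a pseudo-Anosov element. Exchanging $V$ and $W$ if necessary, we may assume that $C$ contains no meridian of $W$.

\medskip
\noindent\textit{Case} 1. All the induced groups are trivial.

Then $\G_0$ consists of multitwists about $C$. By Theorem \ref{thm:mc} it contains no non-trivial power of a single twist. Suppose its rank is at least $2$. Then $C$ has three curves, and any two of them support a non-trivial element of $\G_0$. By Theorem \ref{thm:mc}, all three represent the same non-trivial element $u\in\pi_1(W)$ up to conjugacy and inversion. A pair of pants of $\Sigma-C$ shows that a product of three conjugates of $u^{\pm1}$ is trivial. This is impossible in the first lower central quotient in which $u$ survives, since there $u$ is central and of infinite order. So $\G_0$ is cyclic.

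\medskip
\noindent\textit{Case} 2. Some $f\in\G_0$ is pseudo-Anosov on a component $Y$ of $\Sigma-C$.

We first show that $Y$ is incompressible in $W$. Suppose $Y$ contains a meridian $b'$, necessarily non-peripheral, and choose $c\in C$. Let $b=b'$ if $b'$ is non-separating. Otherwise let $b$ be the non-separating meridian on the side of $b'$ away from $c$. Then $b$ is the only non-separating meridian of $W$ missing $c$. Indeed, by Lemma \ref{lem:wave} a second one would give a meridian of the solid torus $W_b$ missing $c$, and $c$ would be null-homotopic in $W$. Hence $f(b)=b$, and so $b\neq b'$. Then $Y$ contains a non-peripheral separating curve of $\Sigma$, which forces $Y$ to be the only component of $\Sigma-C$. As $f$ fixes $b$, we get $b\in C$, a contradiction.

Finitely generated subgroups of free groups are undistorted, so $f$ acts on the conjugacy classes of $\pi_1(W)$ with exponential growth. Thus its image in $\mathrm{Out}(\pi_1(W))=\mathrm{GL}_2(\Z)$ is hyperbolic. The eigenvalues of $f$ on $H$ are those on $H_1(W)$ and their inverses, so none has modulus $1$. Therefore $f$ is also hyperbolic on $H_1(V)$, and it fixes no non-separating curve. So $C$ is a single separating curve $\gamma$, bounding one-holed tori $P$ and $P'$. It is not a meridian of $V$, for otherwise $f$ would fix the unique non-separating meridian of $V$ in $P$.

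A hyperbolic outer automorphism of the free group $\langle x,y\rangle$ is induced by an Anosov map of a punctured torus. So its periodic conjugacy classes are those of the powers of $[x,y]$. A non-trivial commutator in a free group is not a proper power \cite{Sch}, and a pair whose commutator is conjugate to $[x,y]^{\pm1}$ is a basis \cite{Ni}. Hence $\pi_1(P)$ maps isomorphically onto $\pi_1(V)$ and onto $\pi_1(W)$. By \cite[Theorem 10.2]{He1} both handlebodies are products $P\times I$. The product structures give homeomorphisms $j_V,j_W:P\to P'$ fixing $\gamma$ pointwise.

The classes preserving $P$ and $V$ are exactly the classes $h\cup j_Vhj_V^{-1}$ with $h\in\MCG(P,\partial P)$. Indeed, these extend over $V$. A class that preserves $V$ and is the identity on $P$ acts trivially on $H_1(P')$, so it is a power of $T_\gamma$, and it is trivial by Theorem \ref{thm:mc}. The same holds for $W$. So the subgroup of $\G$ preserving $P$, of index at most $2$, is the centralizer of $j_W^{-1}j_V$ in $\MCG(P,\partial P)$ modulo the boundary twist (compare \cite{Se2}). The boundary twist has infinite order in the abelianization, so this quotient is the centralizer of an element of $\mathrm{SL}_2(\Z)$. Such a centralizer is virtually cyclic or the whole group.
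\end{proof}

\subsection{Lines between the handlebodies}
For the next three lemmas, assume that $\G$ contains a pseudo-Anosov element $f$. By a \emph{line} we mean a geodesic $\ell:\R\to X$ from $\xi_V$ to $\xi_W$, parametrized so that $\beta_V(\ell(t))=t$. Put $\mu=\inf_X(\beta_V+\beta_W)\geq-\infty$.

\begin{lemma}\label{lem:line}
There exists a line, and $\beta_V+\beta_W=\mu$ along every line.
\end{lemma}
\begin{proof}
Let $\Psi(x,y)=\beta_V(x)+d(x,y)+\beta_W(y)$. Then $\Psi(x,y)\geq\beta_V(x)+\beta_W(x)\geq\mu$. Let $r_V$ and $r_W$ be any rays to $\xi_V$ and $\xi_W$. For each $z\in X$ the triangle inequality gives $\limsup\Psi(r_V(n),r_W(n))\leq\beta_V(z)+\beta_W(z)$. Hence $\Psi(r_V(n),r_W(n))\to\mu$. Applied to the two halves of a line, this proves the second assertion. If $\beta_V+\beta_W$ attains $\mu$ at $z$, the inequality $\Psi\geq\mu$ shows that the two rays from $z$ form a line. So it suffices to show that $\Psi$ attains $\mu$.

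Since $f$ fixes $\xi_V$ and $\xi_W$, its displacement is bounded by some $R$ on both rays. By convexity the same bound holds on the segments $[r_V(n),r_W(n)]$. For large $n$ we have $\lambda_2<1/8$ at both ends of this segment, and the segment leaves $U$ because $V\neq W$. Let $x_n\in U_V$ and $y_n\in U_W$ be its first and last points with $\lambda_2=1/8$. Then $\Psi(x_n,y_n)\leq\Psi(r_V(n),r_W(n))$, so $\Psi(x_n,y_n)\to\mu$.

We claim that $\lambda_1$ is bounded below at the points $x_n$ and $y_n$. Choose $x'\in\T$ near $x_n$, and a path in $\T$ from $x'$ to $f(x')$ staying within $R+2$ of $x_n$. On this path $\lambda_2\geq\epsilon:=e^{-R-2}/8$. Take $\epsilon'<1$ as in (H2). In genus $2$, distinct disjoint non-separating curves are homologically independent. So at each point of the path, at most one non-separating curve is shorter than $\epsilon'$. If $\sqrt{4\pi}\,e^{R+2}\lambda_1(\pi(x_n))<\epsilon'$, then by (H1) there is exactly one. It is then constant along the path and hence fixed by $f$, a contradiction. The same argument applies to $y_n$.

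By Mahler's criterion, after passing to a subsequence there are $x,y\in X$ and $h_n,k_n\in\MCG(\Sigma)$ with $d(x_n,h_nx)\to0$ and $d(y_n,k_ny)\to0$. We have $\lambda_2=1/8$ at $x$ and $y$, so $x\in U_{V'}$ and $y\in U_{W'}$ for some handlebodies $V'$ and $W'$. For large $n$ we have $h_nV'=V$ and $k_nW'=W$. Hence
\[\Psi(h_nx,k_ny)=\beta_{V'}(x)+d(x,h_n^{-1}k_ny)+\beta_{W'}(y).\]
This sequence tends to $\mu$, and by Lemma \ref{lem:discrete} it is eventually constant.
\end{proof}

By \cite[Theorem II.2.14]{BH}, the union of the lines is a closed convex subset $K\times\R$ of $X$, where $\beta_V$ is the second coordinate. The group $\G$ acts on $K$ by isometries and trivially on $\R$. By Lemma \ref{lem:ray}(3) and irreducibility, no line lies in a wall.

\begin{lemma}\label{lem:straight}
No line has a break.
\end{lemma}
\begin{proof}
A line has finitely many breaks, by Lemmas \ref{lem:break} and \ref{lem:ray}(1). For $m\geq1$ consider the convex function
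\[\Phi(z_1,\dots,z_m)=\beta_{L_V}(z_1)+\sum_{i=1}^{m-1}d(z_i,z_{i+1})+\beta_{L_W}(z_m)\]
on $\Sg^m$. By Lemmas \ref{lem:ray} and \ref{lem:line}, every line $\ell$ satisfies $\beta_{L_V}(\pi\ell(t))=t$ for $t\ll0$ and $\beta_{L_W}(\pi\ell(t))=\mu-t$ for $t\gg0$. Hence for $t_1<\dots<t_m$,
\begin{equation}\label{eq:phi}
\Phi(\pi\ell(t_1),\dots,\pi\ell(t_m))\leq\mu,
\end{equation}
with equality exactly when $\ell$ has no break at any other time.

We show that the sequence of walls at which a line breaks is locally constant on $K$. Suppose $\ell$ has no break. Then the gradient of $\beta_{L_V}+\beta_{L_W}$ vanishes along $\pi\ell$, so this function has minimum $\mu$. Equality then holds in \eqref{eq:phi} for $m=1$, every line and every $t_1$. So no line has a break.

Suppose instead that $\ell$ breaks exactly at $t_1,\dots,t_m$, over $D_1,\dots,D_m$. By Lemma \ref{lem:break} the breaks give a critical point of $\Phi$ on $D_1\times\dots\times D_m$, so the minimum there is $\mu$. For small $\epsilon>0$, the inequality $d(\pi\ell(t_i-\epsilon),\pi\ell(t_i+\epsilon))<2\epsilon$ persists for nearby lines. So a nearby line has a break near each $\ell(t_i)$, on the same wall. Equality must hold in \eqref{eq:phi} for these breaks, and thus there are no others.

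As $K$ is connected, all lines have the same sequence of walls. Then $f$ preserves each of these walls, so the sequence is empty.
\end{proof}

\begin{lemma}\label{lem:pa}
The group $\G$ is finitely generated and virtually free.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:straight}, each line projects to a geodesic which is an $L_V$-flow line in one direction and an $L_W$-flow line in the other. The behavior of norms along it shows that $L_V\cap L_W=0$. Complete a basis of $L_V$ to a symplectic basis by vectors of $L_W\otimes\Q$. Along an $L_V$-flow line their Gram matrix is $e^tB+e^{-t}AB^{-1}A$, which tends to $0$ as $t\to-\infty$ only if $A=0$. So the lines project to vertical geodesics $\{z\}\times\R$ in the totally geodesic submanifold
\[\mathcal Y=\{iB\mid B>0\}\cong\HH\times\R,\]
whose second coordinate is $\beta_{L_V}$. This defines a map $p:K\to\HH$. The stabilizer $\Gamma$ of the ordered pair $(L_V,L_W)$ in $\mathrm{Sp}(H)$ embeds in $\mathrm{GL}(L_V)=\mathrm{GL}_2(\Z)$. Its image contains a congruence subgroup, so $\HH/\Gamma$ has finite area. The map $p$ is equivariant for $\G\to\Gamma$.

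Each line meets $\T$, where $\pi$ is a local isometry. So $p$ is locally distance preserving and sends geodesics to geodesics. It is therefore an isometry onto a closed convex set. The kernel of the action of $\G$ on $K$ fixes a point of $\T$, so it is finite. Since $\G$ is virtually torsion-free and $\mathrm{GL}_2(\Z)$ is virtually free, $\G$ is virtually free.

For a component $D$ of $\D$, the intersection $D\cap\mathcal Y$ is empty or a complete totally geodesic submanifold of $\HH\times\R$. So either its projection to $\HH$ lies in a geodesic, or it contains a plane $\HH\times\{t\}$. In the second case the connected set $K\times\{t\}$ lies in a single wall, which is then preserved by $f$. This is impossible. Hence the set
\[\Omega=\{z\in\HH\mid(\{z\}\times\R)\cap\D=\emptyset\}\]
has full measure.

Suppose two points of $p(K)\cap\Omega$, given by lines $\ell$ and $\ell'$, differ by an element of $\Gamma$. This element lifts to $h\in\MCG(\Sigma)$ with $h\ell(0)=\ell'(0)$. Both lines lie in $\T$, so $h\ell=\ell'$ by unique path lifting. Then $hU_V$ meets $U_V$ and $hU_W$ meets $U_W$, so $h\in\G$. Thus $p(K)/\G\to\HH/\Gamma$ is injective off a null set, and $p(K)/\G$ has finite area.

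The image of $\G$ in $\mathrm{Isom}(\HH)$ is discrete. If it is elementary, it is virtually cyclic. Otherwise $p(K)$ contains the convex hull of its limit set, so its convex core has finite area. A Fuchsian group with this property is finitely generated \cite[Theorem 10.1.2]{Be}.
\end{proof}

Lemmas \ref{lem:nopa} and \ref{lem:pa} together give the following.

\begin{theorem}\label{thm:two}
The Goeritz group of an irreducible Heegaard splitting of genus $2$ is finitely generated and virtually free. In particular, it is finitely presented.
\end{theorem}

\section{Example: the connected sums of $\mathbb S^2\times\mathbb S^1$ and lens spaces}\label{sec:ex}

Let $n=g-1\geq2$, and let
\[M=(\mathbb S^2\times\mathbb S^1)\,\#\,L(p_1,q_1)\,\#\cdots\#\,L(p_n,q_n),\]
where $p_2,\dots,p_n$ have a common prime factor $p$. For $g=3$ this allows any two lens spaces. Let $(V,W;\Sigma)$ be the connected sum of genus-$1$ splittings, and let $P_0,P_1,\dots,P_n\subset\Sigma$ be the corresponding one-holed tori. Then $\pi_1(V)$ is free on the cores $x_0,\dots,x_n$, and $\pi_1(M)$ is obtained by imposing $x_i^{p_i}=1$ for $i\geq1$.

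Let $\chi:\pi_1(M)\to\Z$ be the epimorphism with $\chi(x_0)=1$. A tilde denotes the associated infinite cyclic cover, $s$ the generating deck transformation, and $\Lambda=\Z[s^{\pm1}]$. If $e_i$ is a lift of $x_i$, then
\[H_1(\widetilde V)=\bigoplus_{i=1}^n\Lambda e_i,\qquad H_1(\widetilde M)=\bigoplus_{i=1}^n(\Lambda/p_i)e_i.\]

There are finitely many conjugacy classes of torsion elements in $\pi_1(M)$, and $\chi$ is unique up to sign. So the elements of $\G$ that preserve $\chi$, and whose lifts multiply each $e_i\in H_1(\widetilde M)$ by a power of $s$, form a subgroup $\G'$ of finite index. A lift of $f\in\G'$ acts on $H_1(\widetilde V)$ by a matrix $(\alpha_{ij})\in\mathrm{GL}_n(\Lambda)$, with $e_j\mapsto\sum_i\alpha_{ij}e_i$. The matrix is defined up to a power of $s$, and $p_i$ divides $\alpha_{ij}$ for $i\neq j$.

Modulo $p$ the matrix is upper triangular, so its diagonal entries are units and are multiplicative in the lift. Moreover $\alpha_{22}$ is a power of $s$ modulo $p$. We replace $\G'$ by the finite-index subgroup on which the same holds for $\alpha_{11}$. Let $\Lambda_p=\Lambda/p$, and regard $\Lambda_p\rtimes\Z$ as the group of maps $z\mapsto s^kz+w$ of $\Lambda_p$.

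\begin{lemma}\label{lem:rho}
The formula $\rho(f)(z)=\alpha_{11}^{-1}(\alpha_{22}z+\alpha_{21}/p_2)$ defines a homomorphism $\rho:\G'\to\Lambda_p\rtimes\Z$.
\end{lemma}
\begin{proof}
The formula does not depend on the lift. For a product of matrices we have $(\alpha\alpha')_{21}=\sum_k\alpha_{2k}\alpha'_{k1}$, and the terms with $k\geq3$ are divisible by $p_2p$. Hence
\[(\alpha\alpha')_{21}/p_2\equiv(\alpha_{21}/p_2)\alpha'_{11}+\alpha_{22}(\alpha'_{21}/p_2)\pmod p,\]
which is the required identity.
\end{proof}

Let $a\subset P_1$ and $b\subset P_2$ be the non-separating meridians of $V$ and of $W$ respectively. Let $\tilde a$ be the lift of $a$ dual to $e_1$, and $\tilde b$ the lift of $b$ representing $p_2e_2$ in $H_1(\widetilde V)$. For an arc $\eta$ from $a$ to $b$, define $k(\eta)$ so that the lift of $\eta$ starting on $\tilde a$ ends on $s^{k(\eta)}\tilde b$.

\begin{lemma}\label{lem:eye}
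The eyeglass twist $u_\eta$ lies in $\G'$, and $\rho(u_\eta)=\pm s^{k(\eta)}\in\Lambda_p$.
\end{lemma}
\begin{proof}
Put $k=k(\eta)$. The pair of pants bounded by $a$, $b$ and their band sum lifts to $\widetilde\Sigma$. So a lift of $u_\eta$ acts on $H_1(\widetilde\Sigma)$ by
\[z\mapsto z\pm\sum_{j\in\Z}\bigl(\langle s^j\tilde a,z\rangle s^{j+k}\tilde b+\langle s^{j+k}\tilde b,z\rangle s^j\tilde a\bigr).\]
Since $\tilde a$ vanishes in $H_1(\widetilde V)$, this sends $e_1$ to $e_1\pm p_2s^ke_2$ and fixes the other $e_i$.
\end{proof}

\begin{theorem}\label{thm:sum}
The Goeritz group of this reducible genus-$g$ splitting is not finitely presented.
\end{theorem}
\begin{proof}
Take a curve $l\subset P_0$ with $\chi(l)=1$, and a curve $c$ crossing each of $a$, $b$ and $l$ once. The curve $T_l^m(c)$ is divided by $a\cup b$ into two arcs $\eta_m$ and $\eta'_m$, and $|k(\eta_m)-k(\eta'_m)|=|\chi(c)\pm m|$. The two arcs are attached to opposite sides of $a$ and of $b$. So the two band sums are disjoint, and $u_{\eta_m}$ commutes with $u_{\eta'_m}$. This pair defines a homomorphism $\Z^2\to\G'$, and hence a class in $H_2(\G';\Z)$.

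By the Wang sequence, the group of $\Z$-coinvariants of $H_2(\Lambda_p;\Z)=\bigwedge^2\Lambda_p$ injects into $H_2(\Lambda_p\rtimes\Z;\Z)$. It is a $\Z/p$-vector space with basis $1\wedge s^j$, $j\geq1$. By Lemma \ref{lem:eye}, our classes map to $\pm1\wedge s^j$ with $j=|\chi(c)\pm m|$. So $H_2(\G';\Z)$ is not finitely generated, and neither $\G'$ nor $\G$ is finitely presented.
\end{proof}

\section{The mapping class groups of some weakly reducible splittings}\label{sec:weak}

Throughout the section, $\Sigma$ has genus $g\geq3$, and we fix the following.
\begin{itemize}
\item Disjoint curves $a$ and $b$ with connected complement.
\item The closed surface $F$ of genus $g-2$ obtained by cutting along both and capping.
\item An integer $N\geq4$, large enough in terms of $g$ for the proof of Lemma \ref{lem:index}.
\end{itemize}
We call a splitting $(V,W;\Sigma)$ \emph{distant} if $a\in\M(V)$, $b\in\M(W)$, and
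\[d(b,\M(V_a))\geq N,\qquad d(a,\M(W_b))\geq N\]
in the curve graphs of $\Sigma_a$ and $\Sigma_b$. The handlebodies $V_a$ and $W_b$ can be chosen freely and independently, so distant splittings exist by (C1).

\subsection{The uniqueness of the weak reduction}
The next property is a variant of keenness; compare E's keen weakly reducible splittings \cite{E}.

\begin{lemma}\label{lem:unique}
In a distant splitting, let $a'\in\M(V)$ and $b'\in\M(W)$ be non-separating and disjoint, possibly parallel. Then $a'=a$ and $b'=b$. In particular, the splitting is irreducible and $\G$ fixes $a$ and $b$.
\end{lemma}
\begin{proof}
Put the four curves in pairwise minimal position. By symmetry, suppose $a'\neq a$, and let $m\in\M(V_a)$ be given by Lemma \ref{lem:wave}. Then $m$ and $b$ fill $\Sigma_a$. In particular $a'$ crosses $b$, so $b'\neq b$, and Lemma \ref{lem:wave} also gives $m'\in\M(W_b)$.

In $F$, regard the two caps of $b$ as vertices and the arcs of $m-b$ as edges. The complementary regions of this graph are disks, so it carries $H_1(F)$, which has rank at least $2$. At most one edge meets a cap of $a$. The other edges therefore contain an embedded cycle that is non-trivial in $H_1(F)$.

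This cycle gives an essential curve $e$ in $\Sigma_b$ disjoint from $a$. It consists of subarcs of $a'$ and at most one chord in each cap of $b$. Since $a'$ misses $b'$, the curve $e$ meets $m'$ at most once. Hence $d(a,m')\leq d(a,e)+d(e,m')\leq3$, a contradiction.

A non-separating reducing curve would give a pair with $a'=b'$, and a separating one would give two different pairs. So the splitting is irreducible.
\end{proof}

Let $\PMCG(F,k)$ be the pure mapping class group of $F$ with $k$ marked points. Mark four points $x_1,x_2,y_1,y_2$, and define
\[\K_{g-2}=\ker\bigl(\PMCG(F,4)\to\PMCG(F,2)\times\PMCG(F,2)\bigr),\]
where the two maps remember $(x_1,x_2)$ and $(y_1,y_2)$ respectively.

\begin{lemma}\label{lem:index}
The Goeritz group of a distant splitting has a subgroup of finite index isomorphic to $\K_{g-2}$.
\end{lemma}
\begin{proof}
Let $S\leq\MCG(\Sigma)$ be the stabilizer of the oriented curves $a$ and $b$. Let $S_a\leq\MCG(\Sigma_a)$ and $S_b\leq\MCG(\Sigma_b)$ be the stabilizers of the oriented curves $b$ and $a$ respectively. The kernel of the natural map $\theta:S\to S_a\times S_b$ lies in $\G$. By Lemma \ref{lem:unique}, $\G\cap S$ has finite index in $\G$.

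By (C1), the points of $\M(V_a)$ nearest to $b$ form a set whose diameter is bounded in terms of $g$. A class preserving $V_a$ and $b$ preserves this set. For large $N$ there are only finitely many such classes, by (C2). The same holds for $W_b$ and $a$. So $\theta(\G\cap S)$ is finite, and $\ker\theta$ has finite index in $\G$.

Finally, $S/\langle T_a,T_b\rangle=\PMCG(F,4)$, while $S_a/\langle T_b\rangle$ and $S_b/\langle T_a\rangle$ are the two copies of $\PMCG(F,2)$. As $\theta$ maps $\langle T_a,T_b\rangle$ isomorphically onto $\langle T_b\rangle\times\langle T_a\rangle$, we get $\ker\theta\cong\K_{g-2}$.
\end{proof}

\subsection{The groups $\K_h$}
Give $F$ a complex structure, and let $\mathbb D$ be the open unit disk.

\begin{lemma}\label{lem:kh}
For $h\geq2$, the group $\K_h$ is not finitely generated.
\end{lemma}
\begin{proof}
Let $Q_k$ be the space of ordered $k$-tuples of distinct points of $F$. By the Birman exact sequence, $\K_h$ is the kernel of $\pi_1(Q_4)\to\pi_1(Q_2)\times\pi_1(Q_2)$. Let $\widehat Q_2$ be the universal cover of $Q_2$, and let $\mathcal C$ be the preimage of $Q_4\subset Q_2\times Q_2$ in $\widehat Q_2\times\widehat Q_2$. It is the complement of a divisor, so it is connected and $\pi_1(\mathcal C)=\K_h$.

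Lift the coordinates $x_1$ and $y_1$ to surjective holomorphic submersions $\hat x_1,\hat y_1$ from the two factors to the universal cover $\mathbb D$ of $F$. For $\gamma\in\pi_1(F)$, the function $\hat x_1-\gamma\hat y_1$ has no zero on $\mathcal C$. Its winding number is a homomorphism $w_\gamma:\K_h\to\Z$. The zero sets of these functions in $\widehat Q_2\times\widehat Q_2$ are non-empty, smooth and pairwise disjoint. A small loop around a generic point of the zero set for $\gamma$ has $w_\gamma=1$ and $w_{\gamma'}=0$ for $\gamma'\neq\gamma$. So $\mathrm{Hom}(\K_h,\Z)$ has infinite rank.
\end{proof}

\begin{lemma}\label{lem:k1}
The group $\K_1$ is finitely generated but not finitely presented.
\end{lemma}
\begin{proof}
Now $F$ is an elliptic curve, and the Birman sequence holds with the aspherical quotients $Q_k/F$ by translations in place of $Q_k$. Let $u\mapsto\bar u$ be the universal covering $\mathbb D\to F-\{0\}=Q_2/F$. For $(u,v,w)\in Z=\mathbb D^2\times F$, set
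\[(x_1,x_2,y_1,y_2)=(0,\bar u,w,w+\bar v).\]
Let $\Delta_{ij}=\{x_i=y_j\}\subset Z$ and $\Delta=\bigcup\Delta_{ij}$. As before, $\mathcal C=Z-\Delta$ is the covering of $Q_4/F$ with fundamental group $\K_1$. In particular it is aspherical.

Each $\Delta_{ij}$ is a graph over $\mathbb D^2$, so it is homeomorphic to $\R^4$. The only non-empty intersections are $\Delta_{11}\cap\Delta_{22}$, lying over $\{\bar u=\bar v\}$, and $\Delta_{12}\cap\Delta_{21}$, lying over $\{\bar u=-\bar v\}$. Each is a disjoint union of infinitely many open disks. By the Mayer--Vietoris sequence with compact supports, $H^3_c(\Delta;\Q)$ is infinite-dimensional. By duality it is isomorphic to $H_3(Z,\mathcal C;\Q)$, which injects into $H_2(\mathcal C;\Q)$ because $H_3(Z;\Q)=0$. So $\K_1$ is not finitely presented.

Let $O\subset\mathbb D^2$ be the complement of $\{\bar u=\pm\bar v\}$. Its preimage $\mathcal C_O\subset\mathcal C$ is a bundle over $O$ with fiber a four-times punctured torus, and $\pi_1(\mathcal C_O)\to\pi_1(\mathcal C)$ is onto. The group $\pi_1(O)$ is normally generated by small loops around the removed curves. The map $\mathcal C\to\mathbb D^2$ has local sections everywhere, so these loops have lifts that are null-homotopic in $\mathcal C$. Hence the fundamental group of the fiber maps onto $\K_1$.
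\end{proof}

\begin{theorem}\label{thm:distant}
A distant splitting of genus $g$ is irreducible. If $g=3$, its Goeritz group is finitely generated but not finitely presented. If $g\geq4$, its Goeritz group is not finitely generated and the manifold is hyperbolic.
\end{theorem}
\begin{proof}
By Lemmas \ref{lem:unique}--\ref{lem:k1}, only hyperbolicity remains. The surface $F$ divides the manifold into $V_a$ with a $2$-handle along $b$, and $W_b$ with a $2$-handle along $a$. The first piece has $\Sigma_a$ as a Heegaard surface, and all meridians of its compression body miss $b$. So this splitting has distance at least $N-1\geq3$. The same holds for the second piece. By \cite{Sc}, a manifold with such a splitting contains no essential sphere, disk, annulus or torus. Thus $F$ is incompressible with atoroidal and acylindrical sides. For $g\geq4$ it has genus at least $2$, and Thurston's hyperbolization theorem for Haken manifolds applies.
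\end{proof}

\subsection{Adding a summand}
The two constructions can be combined.

\begin{theorem}\label{thm:five}
For every $g\geq4$, there is a reducible splitting of genus $g+1$ whose Goeritz group is not finitely generated.
\end{theorem}
\begin{proof}
Take the genus-$g$ splitting $(V,W;\Sigma)$ of Section \ref{sec:ex} with all $p_i=2$, together with $a$, $b$ and $\chi$. The restriction of $\chi$ to $\Sigma-a$ extends over $\Sigma_a$. The complement of any non-separating curve in $\Sigma_a$ has genus at least $2$, so it contains a one-holed torus on which $\chi$ vanishes. By (C1) we can choose such a torus, missing the caps, whose boundary $\gamma$ is as far as we like from $\M(V_a)\cup\{b\}$.

By (C1) and (C3), $\M(V_a)$ has bounded projection to the annular curve graph of $\gamma$. By (C3) again, for large $k$ every geodesic from $T_\gamma^{-k}(b)$ to $\M(V_a)$ passes within distance $1$ of $\gamma$. So $V'=T_\gamma^kV$ satisfies $d(b,\M(V'_a))\geq N$. Modify $W$ to $W'$ in the same way. Then $(V',W';\Sigma)$ is a distant splitting of a manifold $M'$, which is hyperbolic by Theorem \ref{thm:distant}. The twists used act trivially on $H_1(\Sigma)$ and have lifts acting trivially on $H_1(\widetilde\Sigma)$. So $\chi$, the modules of Section \ref{sec:ex} and the computation in Lemma \ref{lem:eye} are unchanged.

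Now take the connected sum with the genus-$1$ splitting of $L(2,1)$, and let $\G$ be the resulting Goeritz group. By the Kurosh theorem, an automorphism of $\pi_1(M')*\Z/2$ sends each factor to a conjugate of itself. By Mostow rigidity, $\mathrm{Out}(\pi_1(M'))$ is finite. So a subgroup of finite index in $\G$ acts on each factor by a conjugation. It is contained in the subgroup $\G''$ of elements that preserve $\chi$ and whose matrices, modulo $2$, are diagonal with $\alpha_{11}=\alpha_{22}$.

The formula of Lemma \ref{lem:rho} defines a homomorphism from $\G''$ to the abelian torsion group $\Lambda/2$. The eyeglass twists $u_\eta$ lie in $\G''$, and $k(\eta)$ takes infinitely many values by the proof of Theorem \ref{thm:sum}. So the image is infinite, and neither $\G''$ nor $\G$ is finitely generated.
\end{proof}

\section{The space of Heegaard splittings}

Johnson and McCullough \cite{JM} introduced the space $\mathcal H(M,\Sigma)=\Diff(M)/\Diff(M,\Sigma)$ of Heegaard surfaces equivalent to $\Sigma$. In genus at least $2$ they obtained an exact sequence
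\[1\to\pi_1(\Diff(M))\to\pi_1(\mathcal H(M,\Sigma))\to G(M,\Sigma)\to1,\]
where $G(M,\Sigma)$ is the kernel of $\pi_0(\Diff(M,\Sigma))\to\pi_0(\Diff(M))$.

\begin{theorem}
If $M$ is a closed orientable hyperbolic $3$-manifold and $\Sigma$ has genus $2$, then $\pi_1(\mathcal H(M,\Sigma))$ is finitely generated and virtually free. For every $g\geq4$, there is a closed orientable hyperbolic $M$ with a genus-$g$ Heegaard surface $\Sigma$ such that $\pi_1(\mathcal H(M,\Sigma))$ is not finitely generated.
\end{theorem}
\begin{proof}
By Gabai \cite{Ga}, $\Diff(M)$ has finitely many components and each is contractible. So $\pi_1(\mathcal H(M,\Sigma))$ and the Goeritz group are both subgroups of finite index in $\pi_0(\Diff(M,\Sigma))$. A genus-$2$ splitting of a hyperbolic manifold is irreducible. The two assertions now follow from Theorems \ref{thm:two} and \ref{thm:distant}.
\end{proof}

By \cite[Theorem 1.1]{Ig1}, these splittings of genus $g\geq4$ do not have the thick isotopy property.

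\end{document}
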